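\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\tX}{\widetilde X}
\newcommand{\bE}{\overline E}
\newcommand{\hch}{\widehat{ch}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{ex}[equation]{Example}
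\newtheorem{subremark}{Remark}[equation]

\begin{document}

\title[Irregular connections and the Chern character]
{Irregular connections and the Chern character to Deligne cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bloch conjectured, and Reznikov proved, that the Chern classes $c_n$,
$n\ge2$, of a flat bundle on a smooth projective variety are torsion in
Deligne cohomology. We prove this for all integrable algebraic connections
on smooth quasi-projective complex varieties, allowing arbitrary irregular
singularities at infinity.
\end{abstract}

\maketitle

\section*{Introduction}

In 1977, Bloch conjectured that the Chern classes $c_n$, $n\ge2$, of a flat
bundle on a smooth projective complex variety are torsion in Deligne
cohomology \cite{Bloch}. Reznikov proved this in \cite{Rez}. The same
question can be asked, in Deligne--Beilinson cohomology, about a vector
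bundle with an integrable algebraic connection on an open variety. There the
connection may be irregular at infinity, and its monodromy no longer
determines the algebraic bundle.

The following theorem settles the question without any regularity
hypothesis.

\begin{thm}\label{main-intro}
Let $U$ be a smooth quasi-projective complex variety, and let $E$ be an
algebraic vector bundle on $U$ which admits an integrable algebraic
connection. Then $c_n(E)\in H^{2n}_\cD(U,\Z(n))$ is torsion for every
$n\ge2$.
\end{thm}

The proof also gives information when $E$ is trivial. The forms in the next
theorem are those which define the algebraic Chern--Simons classes of Bloch
and Esnault \cite{BE}. They may have poles of any order at infinity.

\begin{thm}\label{CS-intro}
Let $A$ be a square matrix of algebraic $1$-forms on $U$ such that
$dA+A\wedge A=0$. For every $n\ge2$, the class of $\tr(A^{2n-1})$ lies in
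\[
F^nH^{2n-1}(U,\C)\cap H^{2n-1}(U,\Q(n)).
\]
\end{thm}

\begin{ex}\label{ex:curve}
Degree one behaves quite differently. Let $U$ be an elliptic curve with its
origin removed. Every class in $H^1(U,\C)$ is represented by an algebraic
$1$-form, whether or not it lies in $F^1$. It follows that every line bundle
on $U$ has an algebraic connection with trivial monodromy. On the other hand,
$\Pic(U)$ is the elliptic curve itself, and it injects into
$H^2_\cD(U,\Z(1))$. So the monodromy of an irregular connection does not
control $c_1$.
\end{ex}

The earlier results known to us all concern regular singular connections. In
that case the Beilinson Chern classes are the images of the Cheeger--Simons
classes of the local system, by Brylinski \cite{Bry} and
Dupont--Hain--Zucker \cite{DHZ}. Reznikov's argument shows that the
Cheeger--Simons classes are torsion on an open variety too, once it is
combined with a theorem of Mochizuki \cite{M309}. Iyer and Simpson
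\cite{IS07,IS26} used this combination to study the finer classes of
Deligne's canonical extension, for unipotent monodromy at infinity. Bloch and
Esnault, who allow irregular connections, asked in \cite{BE} whether
$\tr(A^{2n-1})$ is always exact at the generic point. We do not answer their
question, but Theorem \ref{CS-intro} reduces it to a case of Beilinson's
Hodge conjecture; see Remark \ref{rem:BE}.

Our argument has some resemblance to the one by which Corti\~nas, Haesemeyer and Weibel compared the
Chern character with the Adams operations in \cite{CHW}. They move the
comparison into a relative term which lives on infinitesimal thickenings, and
which can be computed there weight by weight. What makes this possible is
that forms of positive degree have no cohomology on the infinitesimal site.
Our relative term is a class
$\delta_n$ in $H^{2n-1}(U,\C)/F^n$, the Hodge-theoretic counterpart of cyclic
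homology. We compute it from the decomposition of the connection on the
formal neighbourhood of the boundary. We then
multiply the exponents of this decomposition by a real number $t>0$, and
$\delta_n$ turns out to have only positive weights in $t$. Finally
we use Bott's vanishing theorem, which implies that for
$n\ge2$ the class $\delta_n$ cannot vary with $t$. So it is zero.

Section \ref{sec:log} recalls how forms of logarithmic growth compute Deligne
cohomology, and section \ref{sec:defect} defines $\delta_n$. In section
\ref{sec:rigid} we show that flat bundles on $U$ have only countably many
Chern classes in each degree $n\ge2$. Section \ref{sec:stokes} collects the
facts we need about irregular connections, which are due to Kedlaya,
Malgrange, Mochizuki and Sabbah. The rescaling of exponents, which was
introduced by Mochizuki \cite{M340}, is carried out in section
\ref{sec:scale}. The vanishing of $\delta_n$ is Theorem \ref{thm:vanish}, and
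the two theorems above are deduced from it in section \ref{sec:main}.

Appendix \ref{app:A} gives Reznikov's argument in the form in which we use
it. Nothing in that appendix is new.

\medskip
\noindent{\bf Notation.}
Varieties are smooth, connected and quasi-projective over $\C$. A {\it
compactification} of $U$ is a projective variety $X\supset U$ such that
$D=X\setminus U$ is a divisor with simple normal crossings. Near a point of
$D$ we use coordinates $z_1,\dots,z_d$ in which $D$ is the union of the
$D_i=\{z_i=0\}$ for $i\le\ell$.

A {\it flat bundle} is an algebraic vector bundle together with an integrable
algebraic connection. We write $\Q(n)$ for $(2\pi i)^n\Q$, and
$ch_n^\cD(E)\in H^{2n}_\cD(U,\Q(n))$ for the components of the Chern
character in Deligne--Beilinson cohomology \cite{EV}.

\section{Forms of logarithmic growth}\label{sec:log}

Fix a compactification $X$ of $U$. A smooth function on $U$ has {\it
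logarithmic growth} if, locally along $D$, it and each of its iterated
derivatives by the vector fields
\[
z_i\partial_{z_i},\ \bar z_i\partial_{\bar z_i}\quad(i\le\ell),
\qquad \partial_{z_j},\ \partial_{\bar z_j}\quad(j>\ell)
\]
is bounded by a constant times a power of $\prod_{i\le\ell}|\log|z_i||$. A
form has logarithmic growth if its coefficients do, with respect to the
$dz_i/z_i$, $d\bar z_i/\bar z_i$, $dz_j$ and $d\bar z_j$. These forms make up
a differential graded algebra $L^*$. We write $F^nL^*$ for the sum of its
components of type $(p,q)$ with $p\ge n$.

By \cite[\S2.1]{BKK}, the sheaf version of $L^*$ is filtered
quasi-isomorphic to $\Omega^*_X(\log D)$, and logarithmic growth is preserved
by pullback along morphisms of compactified varieties. Together with
Deligne's degeneration theorem \cite{Del}, the first of these facts gives:

\begin{thm}\label{thm:BKK}
For every $n$, the map $H^*(F^nL^*)\to H^*(U,\C)$ is injective, and its image
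is the Hodge filtration $F^nH^*(U,\C)$.
\end{thm}

\begin{ex}\label{ex:blowup}
Let $\varpi:\tX\to X$ be the real oriented blow-up of the components of $D$.
It is a compact manifold with corners, with interior $U$, on which each
$z_i$, $i\le\ell$, is replaced by polar coordinates $(r_i,\theta_i)$. Since
$2z_i\partial_{z_i}=r_i\partial_{r_i}-\sqrt{-1}\,\partial_{\theta_i}$, every
smooth function on $\tX$ has logarithmic growth.
\end{ex}

\begin{defn}\label{def:bracket}
Let $Q^n$ be the vector space of smooth complex $(2n-1)$-forms $\tau$ on $U$
such that $d\tau\in F^nL^{2n}$. For $\tau\in Q^n$, Theorem \ref{thm:BKK}
provides $\sigma\in F^nL^{2n-1}$ with $d\sigma=d\tau$. We write
\[
[\tau]\in H^{2n-1}(U,\C)/F^n
\]
for the class of $\tau-\sigma$. It does not depend on $\sigma$. The map
$\tau\mapsto[\tau]$ is $\C$-linear, commutes with pullback, and vanishes on
exact forms and on $F^nL^{2n-1}$.
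\end{defn}

Let $C^*$ denote smooth singular cochains on $U$. The groups
$H^*_\cD(U,\Q(n))$ are the cohomology of the fiber of
$C^*(\Q(n))\oplus F^nL^*\to C^*(\C)$, so there is an exact sequence
\begin{equation}\label{eq:les}
H^{2n-1}(U,\Q(n))\to H^{2n-1}(U,\C)/F^n\xrightarrow{\ \iota\ }
H^{2n}_\cD(U,\Q(n))\to H^{2n}(U,\Q(n)).
\end{equation}
In particular, the kernel of $\iota$ is countable.

Recall from \cite{CS} that a {\it differential character} of degree $2n$ is a
homomorphism $\chi$ from smooth $(2n-1)$-cycles to $\C/\Q(n)$ whose values on
boundaries are given by integrating a closed $2n$-form $\omega$, its
curvature. The characters of curvature zero form the group
$H^{2n-1}(U,\C/\Q(n))$. Integrating a $(2n-1)$-form $\tau$ gives a character
$a(\tau)$ of curvature $d\tau$.

If we lift $\chi$ to a complex cochain $h$, then $c=\omega-dh$ is a cocycle
with values in $\Q(n)$. When $\omega\in F^nL^{2n}$, the triple $(c,\omega,h)$
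defines a class $\kappa(\chi)$ in $H^{2n}_\cD(U,\Q(n))$. The map $\kappa$ is
additive, and we normalize signs so that
\begin{equation}\label{eq:kappa}
\kappa(a(\tau))=\iota[\tau]\qquad\text{for }\tau\in Q^n.
\end{equation}

\section{The defect of a connection}\label{sec:defect}

In this section we measure the failure of the monodromy to determine the
Chern character of a flat bundle.

A smooth connection $\nabla$ with curvature $K$ has Chern forms
$ch_n(\nabla)=(-1)^n\tr(K^n)/n!$. They are the curvatures of the
Cheeger--Simons characters $\hch_n(\nabla)$. Given two connections $\nabla_0$
and $\nabla_1=\nabla_0+\alpha$, let $K_s$ be the curvature of
$\nabla_0+s\alpha$, and set
\begin{equation}\label{eq:tau}
\tau_n(\nabla_0,\nabla_1)=
\frac{(-1)^n}{(n-1)!}\int_0^1\tr(\alpha\wedge K_s^{n-1})\,ds.
\end{equation}
We will use the standard facts that
$\tau_n(\nabla_0,\nabla_1)+\tau_n(\nabla_1,\nabla_2)
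-\tau_n(\nabla_0,\nabla_2)$ is exact, and that
\begin{equation}\label{eq:variation}
\hch_n(\nabla_1)-\hch_n(\nabla_0)=a\bigl(\tau_n(\nabla_0,\nabla_1)\bigr).
\end{equation}
If $\nabla$ is integrable, then $\hch_n(\nabla)$ lies in
$H^{2n-1}(U,\C/\Q(n))$ and depends only on the local system $V$ of flat
sections. We also denote it by $\hch_n(V)$.

Any algebraic vector bundle $E$ on $U$ extends to a vector bundle $\bE$ on a
suitable compactification $X$. We call a smooth connection on $E$ {\it
admissible} for $\bE$ if its matrices in local holomorphic frames of $\bE$
consist of $(1,0)$-forms of logarithmic growth. The Chern connection of a
hermitian metric on $\bE$ is an example.

The curvature of an admissible connection has entries in $F^1L^2$, locally on
$X$. Hence its $n$th Chern form is in $F^nL^{2n}$. If $\nabla_0$ and
$\nabla_1$ are both admissible for $\bE$, then \eqref{eq:tau} shows that
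\begin{equation}\label{eq:adm}
\tau_n(\nabla_0,\nabla_1)\in F^nL^{2n-1}.
\end{equation}

\begin{defn}\label{def:defect}
Let $(E,\nabla)$ be a flat bundle on $U$, and let $\nabla'$ be admissible for
some extension $\bE$. Then $d\tau_n(\nabla,\nabla')=ch_n(\nabla')$, so
$\tau_n(\nabla,\nabla')$ is in $Q^n$. The {\it defect} of $(E,\nabla)$ is
\[
\delta_n(E,\nabla)=[\tau_n(\nabla,\nabla')]\in H^{2n-1}(U,\C)/F^n.
\]
\end{defn}

\begin{lem}\label{lem:indep}
The defect does not depend on $X$, $\bE$ or $\nabla'$. It commutes with
pullback along morphisms of varieties.
\end{lem}

\begin{proof}
For fixed $\bE$, independence of $\nabla'$ follows from \eqref{eq:adm}.
Admissible connections pull back to admissible connections, and any two
compactifications are dominated by a third. So it is enough to consider two
extensions $\bE_1$, $\bE_2$ on the same $X$, with Chern connections
$\nabla_1$, $\nabla_2$, and to prove that $[\tau_n(\nabla_1,\nabla_2)]=0$. By
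\eqref{eq:adm}, this class does not depend on the metrics.

Suppose first that both $\bE_i$ are globally generated, of rank $r$. Then
they are pulled back from the tautological bundle on the Grassmannian $G$ of
rank $r$ quotients of $\C^N$, and we may take $N\ge r+n$. Let
$P\to G\times G$ be the variety of isomorphisms between the two tautological
bundles. The identification $\bE_1|_U=\bE_2|_U$ defines a morphism $U\to P$,
and our class is the pullback of the corresponding class in
$H^{2n-1}(P,\C)/F^n$. The fiber of the first projection $P\to G$ is the
variety of surjections $\C^N\to\C^r$, which is $2(N-r)$-connected. Therefore
$H^{2n-1}(P,\C)=H^{2n-1}(G,\C)=0$, and the class vanishes.

In general, choose an ample line bundle $H$ on $X$, and a metric on $H$ with
first Chern form $\omega$. Tensoring both bundles with $H^m$ replaces
$\tau_n=\tau_n(\nabla_1,\nabla_2)$ by
\[
\sum\nolimits_{j=0}^{n-1}\frac{m^j}{j!}\,\omega^j\wedge\tau_{n-j}.
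\]
This is a polynomial in $m$ with coefficients in $Q^n$. By the first case its
class vanishes for all large $m$. Hence so does the class of its constant
term.
\end{proof}

\begin{prop}\label{prop:formula}
For every flat bundle $(E,\nabla)$ and every $n\ge1$,
\[
ch^\cD_n(E)=\kappa\bigl(\hch_n(\nabla)\bigr)+\iota\bigl(\delta_n(E,\nabla)\bigr).
\]
\end{prop}

\begin{proof}
Let $\nabla'$ be a Chern connection on $\bE$. On the projective variety $X$,
the Cheeger--Simons characters of a Chern connection map to the Chern classes
in Deligne cohomology \cite{Bry,DHZ}. Restricting to $U$ gives
$ch_n^\cD(E)=\kappa(\hch_n(\nabla'))$. Now apply \eqref{eq:variation} and
\eqref{eq:kappa}.
\end{proof}

\section{Rigidity}\label{sec:rigid}

The hypothesis $n\ge2$ enters the proof that $\delta_n=0$ only through the
following lemma. Its first step is Bott's vanishing theorem \cite{Bott} in
codimension one.

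\begin{lem}\label{lem:rigid}
Let $S$ be a variety, and let $\cE$ be an algebraic vector bundle on
$U\times S$ with an integrable connection relative to $S$. If $n\ge2$, then
$ch^\cD_n(\cE_s)\in H^{2n}_\cD(U,\Q(n))$ is independent of $s\in S$.
\end{lem}

\begin{proof}
Any two points of $S$ lie in the image of a smooth connected curve, so we may
assume that $S$ is a curve. Let $s$ be a local coordinate on it. Using a
partition of unity, extend the relative connection to a smooth connection of
type $(1,0)$. In a holomorphic frame its matrix is $A+B\,ds$, where $A$ is the
holomorphic matrix of the relative connection and $B$ is smooth. Since $A$ is
relatively integrable, the curvature is divisible by $ds$. The $n$th Chern
form is therefore zero for $n\ge2$.

Thus $ch_n^\cD(\cE)$ maps to zero in $H^{2n}(U\times S,\Q(n))$. By
\eqref{eq:les}, it comes from a class in $H^{2n-1}(U\times S,\C)$. The
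inclusions $U\times\{s\}\subset U\times S$ are homotopic to each other, so the
restriction of that class does not depend on $s$.
\end{proof}

\begin{prop}\label{prop:countable}
Fix $U$ and $n\ge2$. As $(E,\nabla)$ runs over all flat bundles on $U$, the
class $ch^\cD_n(E)$ takes only countably many values.
\end{prop}

\begin{proof}
Write $U=U_0\otimes_k\C$, where $k\subset\C$ is a countable algebraically
closed subfield. Every flat bundle on $U$ is defined over a finitely generated
$k$-subalgebra of $\C$, which we may assume is smooth. It is thus a complex
fiber of a bundle with an integrable relative connection on $U_0\times_kS_0$,
for some smooth connected affine $k$-scheme $S_0$. Up to isomorphism there are
only countably many such families. Each $S_0\otimes_k\C$ is connected, so by
Lemma \ref{lem:rigid} each family contributes a single class.
\end{proof}

\section{Stokes filtrations}\label{sec:stokes}

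This section recalls the structure of a connection near the boundary. Our
general references are \cite[Chapters 11--12]{Sab} and \cite{MStokes}.

Let $M$ be a meromorphic connection on $X$, integrable and with poles along
$D$. We say that $M$ is {\it good} if it is unramifiedly good in the sense of
\cite{MStokes}. Then for each $x\in D$ there is a finite set of {\it
exponents} $\cI_x\subset\cO_{X,x}(*D)/\cO_{X,x}$ and a decomposition
\[
M\otimes\widehat\cO_{X,x}\cong
\bigoplus\nolimits_{f\in\cI_x}(\cO,d+df)\otimes R_f
\]
with each $R_f$ regular singular. The difference of two distinct exponents is
$z^{-m}$ times a unit, for some nonzero $m\in\Z_{\ge0}^\ell$. For $x'\in D$
near $x$, the set $\cI_{x'}$ is the image of $\cI_x$. We choose meromorphic
functions representing the exponents, and denote them by the same letters.

\begin{thm}[Kedlaya, Mochizuki]\label{thm:KM}
For every flat bundle on $U$ there is a proper, surjective, generically finite
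morphism $U'\to U$, and a compactification of $U'$, on which the pullback of
the flat bundle is good.
\end{thm}

This is the resolution of turning points (\cite[Chapter 16]{M340},
\cite{Ked}), followed by a Kawamata covering \cite[Theorem 17]{Kaw} to remove
the ramification of the exponents.

Let $\cA$ be the sheaf of smooth functions on $\tX$ which are holomorphic on
$U$. It is stable under the $z_i\partial_{z_i}$ and $\partial_{z_j}$.

\begin{thm}[Malgrange, Mochizuki, Sabbah]\label{thm:frame}
A good connection $M$ has a locally free lattice $\bE\subset M$, its
Deligne--Malgrange lattice, with the following property. Near each $y\in\tX$
over a point $x\in D$, the module $\cA\otimes\bE$ has a frame in which
\[
\nabla=d+\bigoplus_{f\in\cI_x}
\Bigl(df\cdot1+\sum_{i\le\ell}C_{f,i}\frac{dz_i}{z_i}\Bigr).
\]
Here, for each $f$, the $C_{f,i}$ are commuting constant matrices whose
eigenvalues have real part in $[0,1)$.
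\end{thm}

See \cite{Mal} and \cite[Chapters 2--3]{M340}. We call such a frame {\it
adapted}. The projections $\pi_f$ onto its blocks are flat endomorphisms.

\begin{subremark}
In \cite[Theorem 12.5]{Sab} the decomposition is stated over $\cA(*D)$. It
then respects the lattices automatically. Indeed, its Taylor expansion along
the smooth part of $D$ is an isomorphism of formal connections, and so
preserves Deligne--Malgrange lattices. A section of $\cA(*D)$ whose expansions
along the smooth part of $D$ have no poles lies in $\cA$.
\end{subremark}

\begin{subremark}\label{rem:GAGA}
Since $X$ is projective, GAGA applies to $\bE$ and to $\nabla$. Thus a good
connection on $X$ is the same thing as a flat bundle $E$ on $U$ which is good
along $D$, and $\bE$ is an algebraic extension of $E$.
\end{subremark}

The local system $V$ of flat sections extends uniquely from $U$ to $\tX$. For
$f,g\in\cI_x$ and $y$ over $x$, write $g\le_yf$ if $e^{f-g}$ has moderate
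growth near $y$. Since $f-g$ is zero or a monomial times a unit, this means
that either $g=f$, or
\begin{equation}\label{eq:decay}
\operatorname{Re}(f-g)\le-\epsilon\,|z^{-m}|
\quad\text{near $y$, for some $\epsilon>0$.}
\end{equation}
The {\it Stokes filtration} $V_{y,\le f}$ consists of the $v\in V_y$ such that
$e^fv$ has moderate growth near $y$. In terms of an adapted frame,
$V_{y,\le f}=\bigoplus_{g\le_yf}\pi_gV_y$.

An abstract {\it Stokes filtration indexed by $\cI$} on a local system $V$ is
a family of such filtrations which is locally split in the same way. That is,
near each $y$ over $x\in D$ there is a decomposition
$V=\bigoplus_{g\in\cI_x}V_g$ with $V_{y',\le f}=\bigoplus_{g\le_{y'}f}V_g$ at
all nearby boundary points $y'$. The following Riemann--Hilbert correspondence
is \cite[Theorem 12.16]{Sab}; see also \cite[\S4]{MStokes}.

\begin{thm}[Mochizuki, Sabbah]\label{thm:RH}
Fix a good system of exponents $\cI=\{\cI_x\}_{x\in D}$. Taking flat sections
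is an equivalence between good connections with exponents in $\cI$, and local
systems on $\tX$ with a Stokes filtration indexed by $\cI$.
\end{thm}

Over the smooth part of $D$, the graded quotients of the Stokes filtration form
a local system $\gr V$. Its monodromy around the circles $\varpi^{-1}(x)$ is
the {\it formal monodromy}. Over $D_i$, it acts on the block $f$ of an adapted
frame by $\exp(-2\pi\sqrt{-1}\,C_{f,i})$.

The next lemma says that the Stokes filtration detects which flat
endomorphisms respect the lattice.

\begin{lem}\label{lem:H}
Let $M$ be good, let $y\in\tX$ lie over $x\in D$, and let $p$ be a flat
endomorphism near $y$. Then $p$ lies in $(\cA\otimes\End\bE)_y$ if and only if:
\begin{enumerate}
\item $p$ preserves the Stokes filtration at $y$, and hence at all nearby
boundary points;
\item at all $y'$ near $y$ over the smooth part of $D$, the endomorphism of
$\gr V_{y'}$ induced by $p$ commutes with the formal monodromy.
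\end{enumerate}
\end{lem}

\begin{proof}
Choose an adapted frame at $y$, and write $z^{C_f}$ for
$\prod_i z_i^{C_{f,i}}$. The blocks of $p$ are
\[
p_{fg}=e^{g-f}\,z^{-C_f}\,c_{fg}\,z^{C_g}
\]
for constant matrices $c_{fg}$. Condition (1) says that $c_{fg}=0$ unless
$f\le_yg$. This is necessary even for $p$ to have moderate growth, so we may
assume it.

Fix $f\le_yg$, and let $J$ be the set of $i\le\ell$ such that $f-g$ has no
pole along $D_i$. We claim that $p_{fg}$ has entries in $\cA$ if and only if
\begin{equation}\label{eq:commute}
C_{f,i}\,c_{fg}=c_{fg}\,C_{g,i}\qquad\text{for all }i\in J.
\end{equation}
Suppose that \eqref{eq:commute} holds. Then the powers of $z_i$, $i\in J$,
cancel in $p_{fg}$. If $f=g$, what remains is constant. If $f\ne g$, then by
\eqref{eq:decay} the factor $e^{g-f}$ and all its derivatives vanish to
infinite order along the other $D_i$, and this absorbs the remaining powers.
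So $p_{fg}$ has entries in $\cA$.

Conversely, let $i\in J$. Near a general point of $D_i$, the factor $e^{g-f}$
and the $z_j^{C}$ with $j\ne i$ are holomorphic and invertible. Thus
$z_i^{-C_{f,i}}c_{fg}z_i^{C_{g,i}}$ has entries in $\cA$. These entries are
combinations of functions $z_i^\lambda\log^kz_i$ with
$|\operatorname{Re}\lambda|<1$. Such a combination has an asymptotic expansion
in nonnegative integer powers of $z_i$ only if it is constant. This gives
\eqref{eq:commute}, and proves the claim.

Finally, over a general point of $D_i$ the blocks of $p$ which survive in
$\gr V$ are exactly those for which $f-g$ has no pole along $D_i$. No
eigenvalue of $C_{f,i}$ differs from an eigenvalue of $C_{g,i}$ by a nonzero
integer. So $c_{fg}$ intertwines these two matrices if and only if it
intertwines the corresponding formal monodromies. Therefore the conditions
\eqref{eq:commute}, for all $f$ and $g$, are equivalent to (2).
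\end{proof}

\section{Rescaling the exponents}\label{sec:scale}

Let $(E,\nabla)$ be a flat bundle on $U$ which is good on $X$, with exponents
$\cI$ and local system $V$. For real $t>0$ we have $g\le_yf$ if and only if
$tg\le_ytf$. The Stokes filtration of $V$ can therefore be regarded as indexed
by $t\cI$. By Theorem \ref{thm:RH} and Remark \ref{rem:GAGA}, it then defines a
flat bundle $(E_t,\nabla_t)$ on $U$, with exponents $t\cI$ and
Deligne--Malgrange lattice $\bE_t$. We have $E_1=E$. This is Mochizuki's
deformation \cite[Chapter 4]{M340}.

All the $(E_t,\nabla_t)$ have the same local system. We identify them with
$(E,\nabla)$ as holomorphic bundles with connection on $U$; only the algebraic
structure changes with $t$. By Lemma \ref{lem:H}:

\begin{lem}\label{lem:same}
The subsheaf $\cH\subset\End V$ of flat endomorphisms which lie in
$\cA\otimes\End\bE_t$ is independent of $t$.
\end{lem}

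Let $y\in\tX$ lie over $x\in D$. Choose an adapted frame for $E$ on a small
neighbourhood $W$ of $y$, with projections $\pi_f$, and set
\[
\Theta_W=\sum\nolimits_{f\in\cI_x}df\cdot\pi_f .
\]
The point of the following lemma is that $W$ and $\Theta_W$ do not depend on
$t$.

\begin{lem}\label{lem:local}
For every $t>0$, the matrices of $\nabla-t\Theta_W$ in local holomorphic frames
of $\bE_t$ have entries in $\cA\otimes\Omega^1_X(\log D)$ on $W$.
\end{lem}

\begin{proof}
The property in question is unchanged by a change of frame over $\cA$, and it
is clear at points of $U$. So let $y'\in W$ lie over $x'\in D$. For
$h\in\cI_{x'}$, let $\pi_h$ be the sum of the $\pi_f$ over those $f\in\cI_x$
whose image $h(f)$ is $h$. The $\pi_f$ are sections of $\cH$ on $W$, and each
$f-h(f)$ is holomorphic near $x'$. By Lemma \ref{lem:same},
\[
\Theta_W-\sum\nolimits_h dh\cdot\pi_h
=\sum\nolimits_f d\bigl(f-h(f)\bigr)\cdot\pi_f
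\]
lies in $\cA\otimes\End\bE_t\otimes\Omega^1_X$ near $y'$. It therefore suffices
to consider $\nabla-t\sum_h dh\cdot\pi_h$.

Choose an adapted frame for $E_t$ at $y'$, and let $\pi^t_h\in\cH_{y'}$ be the
projection onto the block with exponent $th$. In this frame,
$\nabla-t\sum_h dh\cdot\pi_h^t$ is visibly logarithmic. Set
\[
u=\sum\nolimits_h\pi_h\,\pi^t_h\in\cH_{y'}.
\]
The families $\{\pi_h\}$ and $\{\pi_h^t\}$ split the same filtration of
$V_{y'}$, so $u$ induces the identity on its graded quotients. Hence $u$ is
unipotent, and $u^{-1}$ also lies in $\cH_{y'}$. Since $u$ is flat and
$u\pi_h^t=\pi_hu$, we have
\[
\nabla-t\sum\nolimits_h dh\cdot\pi_h=
u\circ\Bigl(\nabla-t\sum\nolimits_h dh\cdot\pi^t_h\Bigr)\circ u^{-1}.
\]
By Lemma \ref{lem:same}, $u$ is an automorphism of $\cA\otimes\bE_t$ near $y'$.
The result follows.
\end{proof}

We now patch these local connections together. A similar use of a partition of
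unity, for unipotent monodromy, goes back to Deligne; see \cite{IS07}.

\begin{prop}\label{prop:poly}
For each $n\ge1$ there are classes $\gamma_j\in H^{2n-1}(U,\C)/F^n$ such that
\[
\delta_n(E_t,\nabla_t)=\sum\nolimits_{j=n}^{2n-1}t^j\gamma_j
\qquad\text{for all }t>0.
\]
\end{prop}

\begin{proof}
Cover the compact space $\tX$ by $W_0=U$ and finitely many of the
neighbourhoods $W_1,\dots,W_N$ chosen above. Put $\Theta_{W_0}=0$. Let
$\{\chi_b\}$ be a smooth partition of unity on $\tX$ subordinate to this cover,
and set $\Theta=\sum_b\chi_b\Theta_{W_b}$. Then
\[
\nabla-t\Theta=\sum\nolimits_b\chi_b\,(\nabla-t\Theta_{W_b}).
\]
By Lemma \ref{lem:local} and Example \ref{ex:blowup}, this connection is
admissible for $\bE_t$, for every $t>0$. So
$\delta_n(E_t,\nabla_t)=[\tau_n(\nabla,\nabla-t\Theta)]$.

Because $\nabla$ is integrable, the curvature of $\nabla-st\Theta$ is
$-st\,\nabla(\Theta)+s^2t^2\,\Theta\wedge\Theta$. Substituting in
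\eqref{eq:tau}, we find that
\[
\tau_n(\nabla,\nabla-t\Theta)=\sum\nolimits_{j=n}^{2n-1}t^j\eta_j
\]
for smooth forms $\eta_j$ on $U$ which do not depend on $t$. The left side lies
in the vector space $Q^n$ for all $t>0$, so each $\eta_j$ lies in $Q^n$. Take
$\gamma_j=[\eta_j]$.
\end{proof}

\begin{thm}\label{thm:vanish}
For every flat bundle $(E,\nabla)$ on a variety $U$, and every $n\ge2$, we have
$\delta_n(E,\nabla)=0$. Consequently
$ch_n^\cD(E)=\kappa\bigl(\hch_n(\nabla)\bigr)$.
\end{thm}

\begin{proof}
Let $U'\to U$ be as in Theorem \ref{thm:KM}. The pullback
$H^{2n-1}(U,\Q)\to H^{2n-1}(U',\Q)$ is an injective morphism of mixed Hodge
structures. It is strict, so it remains injective modulo $F^n$. By Lemma
\ref{lem:indep}, we may therefore assume that $(E,\nabla)$ is good on a
compactification $X$.

Set $P(t)=\delta_n(E_t,\nabla_t)$. All the $E_t$ have local system $V$, so
Proposition \ref{prop:formula} gives
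\[
\iota\bigl(P(t)\bigr)=ch_n^\cD(E_t)-\kappa\bigl(\hch_n(V)\bigr).
\]
By Proposition \ref{prop:countable}, the right side takes only countably many
values. The kernel of $\iota$ is countable as well, so $P$ takes only countably
many values on $(0,\infty)$. But $P$ is a polynomial by Proposition
\ref{prop:poly}, so it is constant. Since it has no constant term, it is zero.
In particular $\delta_n(E,\nabla)=P(1)=0$. The last assertion follows from
Proposition \ref{prop:formula}.
\end{proof}

\begin{subremark}
For $n=1$, Proposition \ref{prop:poly} still applies but Proposition
\ref{prop:countable} does not. In Example \ref{ex:curve}, the line bundles
$E_t$ move along a one-parameter subgroup of the elliptic curve.
\end{subremark}

\section{Chern classes of flat bundles}\label{sec:main}

The results stated in the introduction now follow by combining Theorem
\ref{thm:vanish} with Theorem \ref{thm:Rez} of the appendix.

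\begin{proof}[Proof of Theorem \ref{main-intro}]
By Theorems \ref{thm:vanish} and \ref{thm:Rez}, $ch_n^\cD(E)=0$ for all
$n\ge2$. Applying this to the flat bundle $\det E$ shows that $c_1(E)^2$
vanishes rationally. By Newton's identities, $c_n(E)$ is a rational polynomial
of weight $n$ in $c_1(E)$ and the $ch^\cD_j(E)$, $j\ge2$. So for $n\ge2$ it
vanishes in $H^{2n}_\cD(U,\Q(n))=H^{2n}_\cD(U,\Z(n))\otimes\Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{CS-intro}]
Let $E$ be the trivial bundle, with $\nabla=d+A$. The curvature of $d+sA$ is
$(s^2-s)A\wedge A$, so \eqref{eq:tau} gives
\[
\tau_n(d,\nabla)=-\frac{(n-1)!}{(2n-1)!}\,\tr(A^{2n-1}).
\]
The connection $d$ is admissible for the trivial extension of $E$. By Lemma
\ref{lem:indep}, the class of this closed form modulo $F^n$ is
$-\delta_n(E,\nabla)$, which is zero by Theorem \ref{thm:vanish}. By
\eqref{eq:variation}, its class modulo $\Q(n)$ is $\hch_n(\nabla)$, which is
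zero by Theorem \ref{thm:Rez}.
\end{proof}

\begin{rem}\label{rem:BE}
At the generic point of $U$, the Bloch--Esnault class $w_n(E,\nabla)$ is a
nonzero rational multiple of the class of $\tr(A^{2n-1})$. Theorem
\ref{CS-intro} says that it is a Hodge class in $H^{2n-1}(\C(U),\Q(n))$.
Beilinson's Hodge conjecture, in its form for function fields \cite{dJL},
predicts that such classes come from the higher Chow group $CH^n(\C(U),1)$.
This group is zero for $n\ge2$. So that conjecture implies a positive answer to
the question of Bloch and Esnault over $\C$, for regular and irregular
connections alike.
\end{rem}

\begin{ex}\label{ex:cubic}
Theorem \ref{main-intro} gives an obstruction to integrable connections which
is invisible analytically. Let $X$ be a smooth cubic threefold, and let $U$ be
the complement of a smooth hyperplane section. Since $H^3(X)$ injects into
$H^3(U)$, the map from the intermediate Jacobian of $X$ to
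$H^4_\cD(U,\Q(2))$ has a countable kernel $N$.

Given two lines $\Lambda,\Lambda'\subset X$, there is a bundle $E$ of rank $3$
on the affine threefold $U$ whose class in $K_0(U)$ is
$3+[\cO_\Lambda]-[\cO_{\Lambda'}]$. The lines on $X$ form a connected family,
and $U$ has the homotopy type of a complex of dimension $3$. So $E$ is
topologically trivial, and by Grauert's theorem it is holomorphically trivial.
But $ch_2^\cD(E)$ is the image of the Abel--Jacobi class of
$\Lambda-\Lambda'$. Hence $E$ has no integrable algebraic connection unless
that class lies in $N$. By \cite{CG}, the class is not constant as the lines
vary, so it does not always lie in $N$.
\end{ex}

\appendix
\section{Reznikov's Theorem}\label{app:A}

This appendix concerns only local systems. The argument is Reznikov's
\cite{Rez}, with the analytic input supplied by Mochizuki, as in \cite{IS07}.
We need three facts.

First, for $n\ge2$ the class $\hch_n(V)$ is constant on each connected
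component of the variety $\Hom(\pi_1U,GL_r(\C))$. This is the rigidity theorem
of Cheeger and Simons \cite{CS}.

Second, every such component contains a representation which underlies a
polarized complex variation of Hodge structure \cite[Chapter 10]{M309}. In
particular, that representation preserves a nondegenerate hermitian form.

Third, $\hch_n$ is pulled back from a universal homomorphism
\[
\hch_n:H_{2n-1}(GL(\C),\Q)\to\C/\Q(n),
\]
where $GL(\C)$ is regarded as a discrete group. Let $\vol_n$ be its composition
with the projection to $\C/\R(n)$. On $K_{2n-1}(\C)$, the map $\vol_n$ is a
nonzero multiple of the Borel regulator \cite{DHZ,Bur}. So if $k$ is a number
field and $n\ge2$, Borel's theorem \cite{Bor} says that the maps
$\vol_n\circ\sigma$, for the embeddings $\sigma:k\to\C$, are jointly injective
on $K_{2n-1}(k)\otimes\Q$.

\begin{thm}\label{thm:Rez}
For every complex local system $V$ on a variety $U$, and every $n\ge2$, the
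class $\hch_n(V)\in H^{2n-1}(U,\C/\Q(n))$ is zero.
\end{thm}

\begin{proof}
We first show that $\vol_n(V)=0$. By the first two facts, we may assume that
$V$ is isomorphic to the dual of its complex conjugate. Dualizing multiplies
$\vol_n$ by $(-1)^n$. Conjugation acts on $\C/\R(n)$ by $(-1)^{n-1}$. Hence
$\vol_n(V)=-\vol_n(V)$.

The representation variety is defined over $\Q$. By rigidity, we may therefore
assume that $V$ is given by $\rho:\pi_1U\to GL_r(k)$ for a number field
$k\subset\C$. Let $c\in H_{2n-1}(U,\Q)$, and let $\rho_*c$ be its image in
$H_{2n-1}(GL(k),\Q)$. Since $\hch_n$ and the $\vol_n\circ\sigma$ are additive
for direct sums, they vanish on decomposable elements of the Hopf algebra
$H_*(GL(k),\Q)$. So they factor through its indecomposable quotient, which in
degree $2n-1$ is $K_{2n-1}(k)\otimes\Q$.

The first paragraph applies to each of the local systems $\sigma\circ\rho$.
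Thus every $\vol_n\circ\sigma$ kills $\rho_*c$. By Borel's theorem, the image
of $\rho_*c$ in $K_{2n-1}(k)\otimes\Q$ is zero. Hence $\hch_n(V)$ vanishes on
$c$.
\end{proof}

\end{document}
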